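\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cor}{\mathsf{Cor}}
\newcommand{\Ov}{\mathsf{Ov}}
\newcommand{\Par}{\mathsf{Par}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Hard regime of Gaussian mixtures]{A hard regime for isotropic Gaussian mixture models from worst-case lattice problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no polynomial-time algorithm attains the information-theoretic threshold for partial recovery in the $K$-component Gaussian mixture model with identity covariance, equal weights and independent Gaussian centers. The only assumption is subexponential hardness of Learning with Errors, which follows from the worst-case quantum hardness of lattice problems. The result holds when $K$ is polynomially larger than the dimension and the squared separation is a small multiple of $\log K$. In the hard regime, exhaustive search estimates every center consistently, while efficient estimates of the centers and of the labels obey the same bounds as a blind guess.
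\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Let $\mu_1,\dots,\mu_K$ be independent $N(0,\frac{\rho}{p}I_p)$ vectors, and let $G_1^*,\dots,G_K^*$ be the partition of $[n]$ obtained by giving each index an independent uniform label. We observe
\begin{equation}\label{eq:model}
X_i=\mu_k+\xi_i\quad\text{for } i\in G_k^*,\qquad \xi_i\overset{\text{i.i.d.}}{\sim}N(0,I_p).
\end{equation}
This is the standard average-case model of clustering \cite{Lesieur,Banks,EGV24,CV3}. When $p\gg\log K$, all squared distances between centers are close to $\Delta^2:=2\rho$. We ask whether what can be learned from \eqref{eq:model} can be learned efficiently.

With few clusters the answer is positive for exact recovery of the labels. Chen and Yang \cite{ChenYang} showed that for clusters of equal size the minimax cutoff on the squared separation is
\[
4\Big(1+\sqrt{1+\frac{Kp}{n\log n}}\,\Big)\log n,
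\]
and that a semidefinite program attains it when $K\lesssim\log n/\log\log n$. They conjectured that no polynomial-time algorithm attains the cutoff once $K\gg\log n$. Their reason was a more basic conjecture, which originates in statistical physics \cite{Lesieur}: when $K\to\infty$, there is a \emph{hard regime} in which partial recovery is possible, but not in polynomial time.

Much evidence for a hard regime has been gathered since, in the form of lower bounds for low-degree polynomials \cite{EGV24,EGV25,CV1,CV2,CV3}. These bounds apply to one class of algorithms. The general conjecture that would extend them to all algorithms is now known to be false; see \cite{BHJK} and the account in \cite[Section 1.2]{CV3}. This leaves the following question.
\begin{quote}
\emph{Can a hard regime of the isotropic Gaussian mixture model be established for all polynomial-time algorithms, from a worst-case complexity assumption?}
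\end{quote}

Lattice problems do give hardness for mixtures whose components are extremely flat in an unknown direction \cite{CLWE,GVV}. There is a clear obstacle to doing the same for \eqref{eq:model}. Those reductions convert each sample of Learning with Errors (LWE) into a sample of the mixture, and LWE stays hard with any polynomial number of samples. Isotropic mixtures, on the other hand, become easy to learn when the sample size is a large enough polynomial \cite{LiuLi,DK}. A reduction to \eqref{eq:model} must therefore be faithful at one polynomial sample size and cease to be faithful at a larger one.

In this paper we construct such a reduction. Let $p=\lceil K^\alpha\rceil$ and $\rho=\beta\log K$, with constants $0<\alpha<\beta\leq 1/20$, and put
\begin{equation}\label{eq:nstar}
n_*=pK^2e^{-\rho}.
\end{equation}
We show that $n_*$ is the information-theoretic threshold up to a factor $\log K$. With $o(n_*)$ observations no estimator is correlated with a given center. With $n_*\log K$ observations, exhaustive search finds all the centers and groups together polynomially many points of every cluster. Our main result is that, if LWE in dimension $\ell$ requires time $2^{\ell^{1-o(1)}}$, then for every $\nu<1$ and
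\[
n\leq n_*\exp\big((\log K)^{\nu}\big),
\]
every polynomial-time algorithm fails on all but a vanishing fraction of the clusters. Its estimates are asymptotically orthogonal to their centers, and it groups together only $O(1)$ of their points. Under the usual conjecture on noisy sparse parities, each polynomial-time algorithm loses a polynomial factor in sample size.

This establishes the hard regime for partial recovery when the number of clusters is polynomially large. It does not settle the exact recovery conjecture of \cite{ChenYang}, and the regime we obtain is narrower than the predicted one; see Section~\ref{sec:disc}.

The main idea is the following. Noisy parities, and hence LWE, can generate perturbations of $N(0,I_p)$ that depend on $t$ hidden coordinates and vanish when any one of them is integrated out. A Gaussian component is not of this form. It can, however, be matched very accurately along the direction of its mean, with an error in the other $t-1$ directions whose energy is about $te^{-\rho/t}$ times that of the signal. After a random rotation, a direction becomes statistically visible only when the sample carries energy of order $p$ in it. So there is a range of sample sizes in which the signal is visible and the error is not.

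\subsection{Related work}
The sharp threshold for exact recovery with two symmetric components is due to \cite{Ndaoud}. For many components, \cite{Banks} proved that exhaustive search succeeds below the spectral threshold, and \cite{RBO} studied the estimation of centers that are too close for the labels to be decoded. Low-degree bounds were proved in \cite{EGV24,EGV25} in high dimension and in \cite{CV1,CV2,CV3} in moderate and small dimension. The last of these treats exactly the model \eqref{eq:model} with $K>p$, and is the closest to our result. Reductions from planted clique and its variants cover sparse or contaminated models \cite{BR,BB} and rest on average-case conjectures. Reductions from noisy linear equations to sparse equations and to tensor PCA are given in \cite{BBTV,BH}. We know of no earlier reduction from a worst-case problem to \eqref{eq:model}.

Several of our tools are borrowed. Lemma~\ref{lem:lwe} is a variant of the hardness of LWE with sparse secrets \cite{GVV}, and we prove it by the lossy-matrix argument of \cite{GKPV}. The device of letting the reduction plant all clusters but one appears for graph coloring in \cite{KVWX}. We use the second moment method of \cite{IS}, with a correlation bound familiar from statistical query lower bounds \cite{DKS}. Lemma~\ref{lem:heavy} is the search procedure of \cite{GL,KM} on a Gaussian space. The new step is the combination of Lemmas~\ref{lem:g} and~\ref{lem:rot}.

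\subsection{Notation}
Throughout, $0<\alpha<\beta\leq1/20$ are fixed, $K\to\infty$, and
\[
p=\lceil K^\alpha\rceil,\qquad \rho=\beta\log K,\qquad \eps=\frac2K,\qquad \delta=\frac{\beta-\alpha}{2},\qquad r=\Big\lceil\frac3\delta\Big\rceil .
\]
We write $|\cdot|$ for the Euclidean norm and $\theta_k=\mu_k/|\mu_k|$. The standard Gaussian measure in any dimension is $\gamma$, densities on Euclidean spaces are taken with respect to $\gamma$, and $\|\cdot\|$ is the norm of $L^2(\gamma)$. The density of $N(\mu,I_p)$ is $L_\mu(x)=\exp(\ip{\mu}{x}-|\mu|^2/2)$. The orthonormal Hermite polynomials are $H_0,H_1,\dots$. Algorithms may be randomized and non-uniform, and they read real inputs to $K^{O(1)}$ bits. We describe the reduction with real numbers. It samples only from explicit distributions, which can be done to the required precision with negligible error.

\section{Main result}
\label{sec:main}

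An \emph{estimator} returns unit vectors $v_1,\dots,v_K$ and a partition $\hat G_1,\dots,\hat G_K$ of $[n]$. We measure its performance on cluster $k$ by
\[
\Cor_k=\max_{l}|\ip{v_l}{\theta_k}|,\qquad
\Ov_k=\max\big\{|\hat G_l\cap G_k^*|:\ |\hat G_l|\leq 3n/K\big\}.
\]
If $n\leq K^{2-\delta}$, a union bound shows that an estimator which ignores the data has $\Cor_k=o(1)$ and $\Ov_k<r$ with probability tending to one. We call an estimator \emph{$\zeta$-informative} if
\[
\Prob\big(\Cor_K\geq\zeta\ \text{ or }\ \Ov_K\geq r\big)\geq\zeta .
\]
By symmetry, this probability is the expected fraction of clusters on which the estimator passes one of the two bars.

Our reduction starts from the testing problem $\Par(t,d,\lambda)$. A hidden set $S\subset[t]\times[d]$ contains one uniformly random element of each row. The task is to decide whether independent samples $z\in\{\pm1\}^{t\times d}$ are uniform (the null case) or have probability $2^{-td}(1+\lambda\prod_{j\in S}z_j)$ (the planted case). The advantage of a test is the difference between its acceptance probabilities in the two cases.

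\begin{thm}[Reduction from noisy parity]\label{thm:red}
For every $\zeta>0$ there are constants $t_0,C$, depending only on $\alpha,\beta,\zeta$, with the following property. Suppose that $t\geq t_0$, $t\log t=o(\log K)$, $K^{-1/3}\leq\lambda\leq1$, and
\begin{equation}\label{eq:nrange}
n\leq n_*K^{\beta/(2t)}.
\end{equation}
Then, for large $K$, a $\zeta$-informative estimator for \eqref{eq:model} with running time $\mathsf T$ yields a test for $\Par(t,\lfloor p/t\rfloor,\lambda)$ with advantage at least $1/2$ and running time at most $K^C\mathsf T$.
\end{thm}

We apply this under either of two hypotheses. Let $q$ be the least prime above $\ell^2$. An LWE sample with secret $w\in\Z_q^\ell$ is a pair $(c,\ \ip{c}{w}/q+e \bmod 1)$, where $c$ is uniform in $\Z_q^\ell$ and $e\sim N(0,1/\ell)$.
\begin{enumerate}[(H1)]
\item For a given $\kappa\in(1/2,1)$ and all large $\ell$, no algorithm running in time $2^{\ell^\kappa}$ distinguishes LWE samples with a uniform secret from uniform pairs with advantage $2^{-\ell^\kappa}$.
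\item For every $C$, every large enough constant $t$ and all large $d$, no test running in time $d^C$ has advantage $1/2$ for $\Par(t,d,1/2)$.
\end{enumerate}
The reductions of Regev \cite{Regev} have overhead polynomial in $\ell$, the number of samples and the inverse advantage. Hence (H1) holds unless, for infinitely many $\ell$, the shortest independent vectors problem can be approximated within a factor $\ell^{O(1)}$ in \emph{every} $\ell$-dimensional lattice in quantum time $2^{O(\ell^\kappa)}$. The best known algorithms take time $2^{\Theta(\ell)}$, so (H1) is believed for every $\kappa<1$. Hypothesis (H2) is a weak form of the conjecture that noisy $t$-sparse parities take time $d^{\Omega(t)}$ to learn; see \cite{Valiant} for algorithms.

\begin{cor}[Computational lower bound]\label{cor:hard}
Fix $\zeta>0$ and $C'>0$. For large $K$, no estimator running in time $K^{C'}$ is $\zeta$-informative in either of the following cases.
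\begin{enumerate}[(i)]
\item (H1) holds and $n\leq n_*\exp((\log K)^\nu)$ for a fixed $0<\nu<2-1/\kappa$.
\item (H2) holds and $n\leq n_*^{1+c}$, where $c>0$ depends on $\alpha,\beta,\zeta,C'$.
\end{enumerate}
\end{cor}

The second theorem locates the threshold when running time is ignored.

\begin{thm}[Information-theoretic threshold]\label{thm:it}
\leavevmode
\begin{enumerate}[(i)]
\item If $n\geq n_*\log K$, there is an estimator for which, with probability tending to one,
\[
\min_k\Cor_k\geq1-o(1)\qquad\text{and}\qquad\min_k\Ov_k\geq K^{\sqrt\beta}.
\]
\item If $n=o(n_*)$, then $\Cor_K\to0$ in probability for every estimator.
\end{enumerate}
\end{thm}

Under (H1), the whole range $n_*\log K\leq n\leq n_*\exp((\log K)^\nu)$ is therefore a hard regime. In terms of separation, \eqref{eq:nstar} corresponds to the cutoff $\overline\Delta^2=2\log(pK^2/n)$. Exhaustive search succeeds at $\Delta^2=\overline\Delta^2+2\log\log K$. Under (H2), each polynomial-time algorithm still fails at $\Delta^2=(1+c)\overline\Delta^2$ for some $c>0$.

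\section{Simulating the mixture from noisy parities}
\label{sec:sim}

In this section we turn $n$ parity samples into a data set whose law is close to \eqref{eq:model}. We assume the conditions of Theorem~\ref{thm:red} with $t_0\geq\max(2,\beta/\delta)$, so that \eqref{eq:nrange} gives
\begin{equation}\label{eq:nsmall}
n\leq K^{2-\delta}
\end{equation}
for large $K$. Let $d=\lfloor p/t\rfloor$, identify $[t]\times[d]$ with a subset of $[p]$, and put $\theta_S=t^{-1/2}\one_S$. We first simulate the two-component mixture
\[
P_\mu=(1-\eps)N(0,I_p)+\eps N(\mu,I_p),
\]
whose density is $1+\eps(L_\mu-1)$, and then add the other components.

\subsection{Perturbations generated by parities}
Call $g:\R^t\to\R$ \emph{admissible} if it is an explicit sum of $K^{O(1)}$ products,
\[
g(x)=\sum_b w_b\prod_{i=1}^t\psi_{b,i}(x_i),\qquad \sum_b|w_b|\leq K^{1/2},\quad |\psi_{b,i}|\leq1,\quad \E_\gamma\psi_{b,i}=0 .
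\]
By changing the sign of $\psi_{b,1}$ we may take $w_b\geq0$. Given a parity sample $z$, choose the index $b$ with probability $\eps w_b/\lambda$. These probabilities sum to at most one, and with the remaining probability we output $x\sim N(0,I_p)$. If $b$ is chosen, draw the coordinates $x_{ij}$ independently with densities $1+z_{ij}\psi_{b,i}$, and draw the other $p-td$ coordinates from $N(0,1)$.

In the planted case, the only nonconstant monomial in $z$ with nonzero mean is $\prod_{j\in S}z_j$, and its mean is $\lambda$. Expanding the product of the densities therefore shows that
\begin{equation}\label{eq:step1}
x\text{ has density }1+\eps g(x_S)\text{ in the planted case,}\qquad x\sim N(0,I_p)\text{ in the null case.}
\end{equation}

\subsection{Matching one direction and hiding the others}
For $x\in\R^t$ write $u=t^{-1/2}\sum_ix_i$. To obtain $P_{a\theta_S}$ exactly we would need $g=e^{au-a^2/2}-1$, which is not admissible. The next lemma gives a substitute. The two bounds should be compared with $\|e^{au-a^2/2}-1\|^2\asymp K^\beta$.

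\begin{lem}[Choice of the perturbation]\label{lem:g}
Let $a>0$ and $|a^2-\rho|\leq1$. One can compute in time $K^{O(1)}$ an admissible function $g$, symmetric in its $t$ arguments, such that $D=g-(e^{au-a^2/2}-1)$ satisfies
\[
\|\E[D\mid u]\|^2\leq K^{o(1)}\qquad\text{and}\qquad\|D\|^2\leq C\,t\,K^{\beta(1-1/t)},
\]
where $C$ is a universal constant.
\end{lem}

Draw $a$ from the law of $|\mu_K|$, and give up if $|a^2-\rho|>1$, which has probability $o(1)$. Generate $x_1,\dots,x_n$ by \eqref{eq:step1} with the function $g$ of Lemma~\ref{lem:g}. Let $O$ be a uniformly random orthogonal matrix and put
\[
Y_i=Ox_i,\qquad \mu_K=a\,O\theta_S .
\]
Then $\mu_K\sim N(0,\frac\rho pI_p)$. The reduction does not know $\mu_K$.

\begin{lem}[Rotation hides the error]\label{lem:rot}
In the planted case, the conditional law of $(Y_1,\dots,Y_n)$ given $S$ and $\mu_K$ is within total variation distance $o(1)$ of $P_{\mu_K}^{\otimes n}$, uniformly over $S$ and over $\mu_K$ with $||\mu_K|^2-\rho|\leq1$.
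\end{lem}

\subsection{Adding the other components}\label{sec:embed}
The law $P_{\mu_K}$ has a heavy component at the origin, which \eqref{eq:model} does not have. We can hide it because the other components together dominate half of $N(0,I_p)$. Draw $\mu_1,\dots,\mu_{K-1}$ from the prior and let
\[
f_-=\frac1K\sum_{k<K}L_{\mu_k},\qquad f_0=f_-+\frac1K .
\]
Thus $f_0$ is the density of the mixture with its last center moved to the origin. For each $i$, draw $X_i^\circ$ with density $f_0$. Put $X_i=Y_i$ with probability $\min\{1,1/(2f_0(X_i^\circ))\}$, and put $X_i=X_i^\circ$ otherwise.

Let $\iota=\E_\gamma(1/2-f_0)_+$. If $Y_i\sim P_{\mu_K}$, then $X_i$ has density
\[
(f_0-\tfrac12)_++(\tfrac12-\iota)\big(1+\eps(L_{\mu_K}-1)\big).
\]
The density of an observation in \eqref{eq:model} is $(f_0-\frac12)+\frac12(1+\eps(L_{\mu_K}-1))$. The two differ by at most $2\iota$ in $L^1(\gamma)$, and $n\,\E\iota\to0$ by Lemma~\ref{lem:cover}. Together with Lemma~\ref{lem:rot}, this proves the following.

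\begin{lem}[Simulation]\label{lem:sim}
In the planted case and for every $S$, the joint law of $(\mu_1,\dots,\mu_K,X_1,\dots,X_n)$ is within total variation distance $o(1)$ of its law under \eqref{eq:model}.
\end{lem}

\section{Proof of Theorem~\ref{thm:red}}
\label{sec:proofred}

The reduction knows neither $\mu_K$ nor $G_K^*$, so it cannot check whether the estimator has succeeded. We show instead that success produces a short list of sets, one of which contains a constant fraction of $S$. Independent runs then produce lists that overlap, which does not happen in the null case. Below, $c_1,C_1,C_2$ depend only on $\alpha,\beta,\zeta$.

\medskip\noindent{\bf Step 1: a consequence of success that does not involve the labels.}
We work under \eqref{eq:model} and fix the coins of the estimator. For $I\subset[n]$ with $|I|=r$, define $F_I:(\R^p)^r\to\{0,1\}$ as follows. Replace $X_I=(X_i)_{i\in I}$ by the argument of $F_I$, run the estimator, and return $1$ if $I$ lies inside a class of size at most $3n/K$. Let
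\[
A_I=\E_\gamma F_I,\qquad B_I=\E_\gamma\big[F_I\,L_{\mu_K}^{\otimes r}\big].
\]
Call $I$ \emph{good} if $B_I>KA_I+K^{-2r}$. We claim that
\begin{equation}\label{eq:good}
\Prob(\Ov_K\geq r\text{ and no $I$ is good})=o(1).
\end{equation}

If $\Ov_K\geq r$, then $F_I(X_I)=1$ for some $I\subset G_K^*$. Let $\mathcal F_I$ be generated by the centers and $(X_i)_{i\notin I}$. It determines $F_I$, $A_I$ and $B_I$, and
\[
\Prob\big(I\subset G_K^*,\ F_I(X_I)=1\mid\mathcal F_I\big)=K^{-r}B_I .
\]
There are at most $K^{2r}$ sets $I$, so the probability in \eqref{eq:good} is at most $K^{1-r}\sum_I\E A_I+K^{-r}$. The density of an observation is at least $f_-$, whence
\[
A_I\leq2^r\,\E[F_I(X_I)\mid\mathcal F_I]+r\,\gamma\{f_-<1/2\}.
\]
Moreover $\sum_IF_I(X_I)\leq n(3n/K)^{r-1}$. By Lemma~\ref{lem:cover} and \eqref{eq:nsmall}, the probability in \eqref{eq:good} is at most
\[
2^rn\,(3n/K^2)^{r-1}+o(1)\leq6^rK^{2-\delta r}+o(1)=o(1).
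\]

The event that $\Cor_K\geq\zeta$ or some $I$ is good depends only on the centers, the data and the coins. By \eqref{eq:good} and Lemma~\ref{lem:sim}, it has probability at least $\zeta-o(1)$ when a $\zeta$-informative estimator is run on the simulated data, for every $S$.

\medskip\noindent{\bf Step 2: sets obtained from the vectors.}
For each $l$, let $U_l$ be the set of coordinates where $O^Tv_l$ has absolute value at least $\zeta/(2\sqrt t)$. Then $|U_l|\leq4t/\zeta^2$, and by the Cauchy--Schwarz inequality
\[
|\ip{v_l}{\theta_K}|=|\ip{O^Tv_l}{\theta_S}|\leq\zeta/2+\sqrt{|U_l\cap S|/t}.
\]
So if $\Cor_K\geq\zeta$, then $|U_l\cap S|\geq\zeta^2t/4$ for some $l$.

\medskip\noindent{\bf Step 3: sets obtained from the partition.}
Suppose that $I$ is good, and let $F(x_1,\dots,x_r)=F_I(Ox_1,\dots,Ox_r)$. This is a function of $rp$ Gaussian variables that the reduction can evaluate. Write $F=\sum_{T\subset[r]\times[p]}F_T$ for its orthogonal (Hoeffding) decomposition. Let $\eta=a/\sqrt t$ and $\psi(x)=e^{\eta x-\eta^2/2}-1$, and let $\psi_T$ be the product of $\psi$ over the variables in $T$. Since $L_{\mu_K}(Ox)=\prod_{j\in S}(1+\psi(x_j))$,
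\[
\sum_{T\subset[r]\times S}\E_\gamma[F\psi_T]=B_I>KA',\qquad\text{where } A'=A_I+K^{-2r-1}.
\]
Put $s=4(2r+1)$. We have $\|\psi\|_{L^s(\gamma)}\leq2e^{s\eta^2/2}$ and $(A')^{-1/s}\leq K^{1/4}$. For $|T|\leq t/s$, H\"older's inequality gives
\[
|\E_\gamma[F\psi_T]|\leq(A')^{1-1/s}\,2^te^{a^2/2}\leq2^tK^{1/2}A'.
\]
There are $2^{rt}=K^{o(1)}$ sets $T$ in all, so these terms contribute at most $KA'/2$. Hence some $T\subset[r]\times S$ with $|T|>t/s$ has $\E_\gamma[F\psi_T]\geq K^{-2r-1}$. Since $\psi$ is centered, $\E_\gamma[F\psi_T]=\E_\gamma[F_T\psi_T]$. Also $\|\psi_T\|\leq e^{ra^2/2}\leq K^r$. We conclude that
\[
\|F_T\|^2\geq\tau:=K^{-6r-2}.
\]
The reduction applies Lemma~\ref{lem:heavy} with this $\tau$ and $k=rt$ to every $I$, and projects each set that it finds onto $[p]$. The projection of the set $T$ above is a subset of $S$ of size at least $t/(rs)$.

\medskip\noindent{\bf Step 4: the test.}
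One \emph{run} consists of the simulation followed by Steps 2 and 3. It takes time $K^{O(1)}\mathsf T$ and returns at most $K^{C_2}$ subsets of $[p]$, each of size at most $C_1t$. In the planted case, with probability at least $\zeta/2$ one of them contains at least $c_1t$ elements of $S$. We then call the run successful. In each run we also permute the coordinates of $x_1,\dots,x_n$ by one uniform permutation of $[p]$, and undo it in the output. This does not affect the probability of success.

Perform $J$ runs on fresh parity samples. Accept if two sets from different runs have at least $c_1^2t/2$ elements in common.

In the planted case the runs are independent given $S$. If the constant $J$ is large enough, then with probability at least $3/4$ there are $j=\lceil2/c_1\rceil$ successful runs. They give sets $S_1,\dots,S_j\subset S$ with $N:=\sum_i|S_i|\geq jc_1t\geq2t$. By the Cauchy--Schwarz inequality,
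\[
\sum_{i\neq i'}|S_i\cap S_{i'}|\geq\frac{N^2}{t}-N\geq\frac{N^2}{2t}\geq j^2\,\frac{c_1^2t}{2},
\]
so the test accepts.

In the null case the $x_i$ are standard Gaussian by \eqref{eq:step1}. The lists are therefore independent, and their laws are invariant under permutations of $[p]$. A fixed set and a uniformly permuted set, both of size at most $C_1t$, share $k$ or more elements with probability at most $(C_1^2t^2/p)^k$. So the test accepts with probability at most
\[
J^2K^{2C_2}\big(C_1^2t^2/p\big)^{c_1^2t/2}\leq J^2K^{2C_2-\alpha c_1^2t/4}.
\]
This is $o(1)$ if $t_0$ is large enough, which proves the theorem. \qed

\subsection{Proof of Corollary~\ref{cor:hard}}
For (ii), choose a constant $t\geq t_0$ for which (H2) excludes running time $d^{2(C+C')/\alpha}$, and take $c=\beta/(4t)$. Since $n_*\leq K^2$, condition \eqref{eq:nrange} holds and Theorem~\ref{thm:red} applies. For (i) we use the following lemma.

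\begin{lem}[From LWE to noisy parity]\label{lem:lwe}
Let $\ell$ be large, $2\leq t\leq\ell$, $d^t\geq q^{2\ell}$ and $\lambda=2^{1-t}e^{-2\pi^2t^2/\ell}$. A test for $\Par(t,d,\lambda)$ with $N$ samples and advantage $1/2$ yields a distinguisher for LWE with advantage $1/(5N)$, at an additional cost polynomial in $N$, $d$ and $\ell$.
\end{lem}

Take
\[
t=\Big\lfloor\frac\beta2(\log K)^{1-\nu}\Big\rfloor,\qquad \ell=\Big\lfloor\frac{t\log K}{(\log\log K)^2}\Big\rfloor,\qquad d=\lfloor p/t\rfloor .
\]
Then $t\to\infty$, $t\log t=o(\log K)$ and $K^{\beta/(2t)}\geq\exp((\log K)^\nu)$. Also $t\leq\ell$, $\ell\log q=o(t\log d)$ and $\lambda\geq e^{-21t}=K^{-o(1)}$. By Theorem~\ref{thm:red} and Lemma~\ref{lem:lwe}, a $\zeta$-informative estimator with running time $K^{C'}$ gives an LWE distinguisher with running time $K^{O(1)}$ and advantage $K^{-O(1)}$. Since $\ell^\kappa=(\log K)^{\kappa(2-\nu)-o(1)}$ and $\kappa(2-\nu)>1$, this contradicts (H1). \qed

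\section{Proof of Theorem~\ref{thm:it}}
\label{sec:proofit}

\subsection{Upper bound}
We condition on centers that satisfy
\[
\big||\mu_k|^2-\rho\big|\leq p^{-1/3},\qquad|\ip{\theta_k}{\theta_l}|\leq p^{-1/3}\qquad\text{for all }k\neq l,
\]
an event of probability $1-o(1)$. For a unit vector $v$, let $\mathcal B(v)=\{k:|\ip v{\theta_k}|\geq2p^{-1/6}\}$. The Gram matrix of at most $p^{1/3}+1$ of the $\theta_k$ has operator norm at most $2$. It follows that
\begin{equation}\label{eq:incoh}
|\mathcal B(v)|\leq p^{1/3},\qquad\sum_{k\in\mathcal B(v)}\ip v{\theta_k}^2\leq2 .
\end{equation}

\medskip\noindent{\bf A population statistic.}
Let $m$ be the odd integer in $[\rho,\rho+2)$. By Lemma~\ref{lem:hermite},
\[
\Phi(v):=\E H_m(\ip v{X_1})=\Lambda\sum_k(1+o(1))\ip v{\theta_k}^m,\qquad
\Lambda=\frac{\rho^{m/2}}{K\sqrt{m!}}\asymp\rho^{-1/4}K^{-1+\beta/2}.
\]
The terms outside $\mathcal B(v)$ contribute at most $2K(2p^{-1/6})^m=o(1)$ to the sum in absolute value. Thus \eqref{eq:incoh} has two consequences. If $|v-\theta_k|\leq1/m$ for some $k$, then $\Phi(v)=(1+o(1))\Lambda$. If $\Phi(v)\geq\Lambda/4$, then $3(\max_k\ip v{\theta_k})_+^{m-2}\geq1/4-o(1)$, so $v$ is within distance $o(1)$ of some $\theta_k$.

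\medskip\noindent{\bf Estimating the centers.}
Let $\mathcal N$ be a $1/m$-net of the unit sphere with at most $(3m)^p$ points. Let $\hat\Phi(v)$ be the average over the first $\lceil n/2\rceil$ observations of $H_m(\ip v{X_i})$ clipped to $[-K^{1/2},K^{1/2}]$. Lemma~\ref{lem:hermite} and \eqref{eq:incoh} give
\[
\E H_m(\ip v{X_1})^2\leq1+o(1)+O(p^{1/3}e^{2\rho}/K)\leq2,\qquad
\E H_m(\ip v{X_1})^4=O(9^me^{4\rho})\leq K^{1/3}.
\]
Clipping therefore changes the mean by at most $K^{1/3-3/2}=o(\Lambda)$. By Bernstein's inequality and a union bound, with probability $1-o(1)$,
\[
\max_{v\in\mathcal N}|\hat\Phi(v)-\Phi(v)|\leq C\sqrt{\frac{p\log m}{n}}+C\,\frac{K^{1/2}p\log m}{n}+o(\Lambda)=o(\Lambda),
\]
where we used $n\geq pK^{2-\beta}\log K$. Take a maximal $1/2$-separated subset of $\{v\in\mathcal N:\hat\Phi(v)\geq\Lambda/2\}$. By the two consequences above, it consists of $K$ vectors, which can be numbered so that $\max_k|v_k-\theta_k|=o(1)$.

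\medskip\noindent{\bf Estimating the partition.}
Let $\delta_1=\sqrt\beta/20$ and $b=\sqrt{2(1+\delta_1)\log K}$. Put an observation $X_i$ of the second half in $\hat G_l$ if $l$ is the only index with $\ip{v_l}{X_i}\geq b$. Spread all other observations evenly over the classes.

Condition on the first half, and let $X\sim N(\mu_k,I_p)$. The variables $\ip{v_l}X$ have unit variance and pairwise correlations $o(1)$. Their means are $(1+o(1))\sqrt\rho$ for $l=k$ and $o(\sqrt\rho)$ otherwise. Gaussian tail bounds give
\[
\omega_k:=\Prob(\ip{v_k}X\geq b)=K^{-(\sqrt{1+\delta_1}-\sqrt{\beta/2})^2+o(1)}
\]
and, uniformly over $l\neq k$,
\[
\Prob(\ip{v_l}X\geq b)\leq K^{-1-\delta_1+o(1)},\qquad
\Prob(\ip{v_k}X\geq b,\ \ip{v_l}X\geq b)\leq\omega_kK^{-1-\delta_1+o(1)}.
\]
So the threshold rule puts at most $n/(2K)$ points in each class in expectation. The expected number of points of $G_k^*$ that it puts in $\hat G_k$ is
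\[
(1-o(1))\frac{n\,\omega_k}{2K}\geq K^{\sqrt{2\beta}-3\beta/2-\delta_1}\geq K^{1.02\sqrt\beta},
\]
since $\beta\leq1/20$. Chernoff bounds show that, with probability $1-o(1)$, every $k$ has $|\hat G_k|\leq3n/K$ and $|\hat G_k\cap G_k^*|\geq K^{\sqrt\beta}$. This proves (i).

\subsection{Lower bound}
By Section~\ref{sec:embed}, up to total variation $o(1)$, the data can be generated from $n$ samples of $P_{\mu_K}$ and independent randomness. The mutual information between $\mu_K$ and these samples is at most
\[
n\,\E\chi^2(P_{\mu_K}\,\|\,\gamma)\leq n\eps^2\,\E e^{|\mu_K|^2}=O(np/n_*)=o(p).
\]
An output that is independent of $\mu_K$ has $\Cor_K\geq\zeta$ with probability at most $2Ke^{-p\zeta^2/2}$. By Fano's inequality, every estimator has
\[
\Prob(\Cor_K\geq\zeta)\leq\frac{o(p)+\log2}{p\zeta^2/2-\log(2K)}+o(1)=o(1).
\]
This proves (ii). \qed

\section{Discussions}
\label{sec:disc}

We have derived a hard regime of the isotropic mixture from a worst-case assumption. We comment on what the argument does and does not cover.

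\medskip\noindent{\bf Exact recovery.} Our separation is too small for most labels to be decoded, even with known centers. The restriction comes from \eqref{eq:step1}, which produces densities bounded by $2$, whereas a point whose label can be decoded lies where its own component dominates the density. Whether the exact recovery conjecture of \cite{ChenYang} follows from (H1) remains open.

\medskip\noindent{\bf Width of the hard regime.} The low-degree analysis of \cite{CV3} predicts that clustering stays hard until $n$ is at least $K^{3-o(1)}$, far beyond \eqref{eq:nrange}. Our limit is the factor $K^{-\beta/t}$ in Lemma~\ref{lem:g}. We also need $n\ll K^2$ to hide the error in low Hermite degrees, and this forces $K\gg p$. The original prediction of \cite{Lesieur}, in which $K$ is a large constant, is therefore not covered.

\medskip\noindent{\bf Two unbalanced components.} Lemma~\ref{lem:rot} and \eqref{eq:step1} give a detection result by themselves. In either case of Corollary~\ref{cor:hard}, no test running in time $K^{C'}$ distinguishes $N(0,I_p)^{\otimes n}$ from $P_\mu^{\otimes n}$, where $\mu\sim N(0,\frac\rho pI_p)$, with error probabilities tending to zero. So the computational difficulty is already present for two spherical components, when one of them is rare.

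\section{Proof of key lemmas}

\subsection{Proof of Lemma~\ref{lem:g}}
Let $\E_i$ denote integration over $x_i$, and let $\Pi=\prod_{i=1}^t(\mathrm{Id}-\E_i)$. This is the orthogonal projection of $L^2(\gamma)$ onto the span of the products $\prod_iH_{m_i}(x_i)$ with all $m_i\geq1$. The addition formula for Hermite polynomials reads
\[
H_m(u)=\sum_{m_1+\dots+m_t=m}\Big(\frac{m!}{m_1!\cdots m_t!\;t^m}\Big)^{1/2}\prod_{i=1}^tH_{m_i}(x_i).
\]
Hence $\pi_m:=\|\Pi H_m(u)\|^2$ is the probability that $m$ balls thrown into $t$ bins leave no bin empty. In particular
\begin{equation}\label{eq:coupon}
1-\pi_m\leq t(1-1/t)^m,\qquad \pi_m\geq\tfrac12\quad\text{for }m\geq m_0:=\lceil t\log(2t)\rceil .
\end{equation}
The function $\Pi H_m(u)$ has pure Hermite degree $m$, and its inner product with $H_m(u)$ is $\pi_m$. Therefore
\begin{equation}\label{eq:onaxis}
\E[\Pi H_m(u)\mid u]=\pi_mH_m(u),\qquad\|\pi_m^{-1}\Pi H_m(u)-H_m(u)\|^2=\pi_m^{-1}-1 .
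\end{equation}

\medskip\noindent{\bf An unbounded solution.}
Recall that $e^{au-a^2/2}=\sum_{m\geq0}a^mH_m(u)/\sqrt{m!}$. Define
\[
h(u)=\sum_{m\geq m_0}\frac{a^m}{\pi_m\sqrt{m!}}H_m(u),\qquad D^\circ=\Pi h(u)-(e^{au-a^2/2}-1).
\]
By \eqref{eq:onaxis}, only the degrees below $m_0$ survive in $\E[D^\circ\mid u]$. For each fixed $c\in(0,1)$,
\[
\|\E[D^\circ\mid u]\|^2=\sum_{1\leq m<m_0}\frac{a^{2m}}{m!}\leq c^{-m_0}e^{ca^2}=K^{c\beta+o(1)},
\]
because $m_0=o(\log K)$. As $c$ is arbitrary, this is $K^{o(1)}$. By \eqref{eq:coupon} and \eqref{eq:onaxis},
\[
\|D^\circ\|^2\leq K^{o(1)}+2t\sum_{m\geq m_0}\frac{a^{2m}(1-1/t)^m}{m!}\leq K^{o(1)}+2t\,e^{a^2(1-1/t)}.
\]
Thus $D^\circ$ satisfies both bounds of the lemma.

\medskip\noindent{\bf Truncation.}
Bounding each coefficient of $H_m$ by its absolute value gives $\sum_ma^m|H_m(u)|/\sqrt{m!}\leq e^{a|u|+a^2/2}$. Since $H_m'=\sqrt m\,H_{m-1}$, we obtain
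\[
|h(u)|\leq2e^{a|u|+a^2/2},\qquad|h'(u)|\leq2a\,e^{a|u|+a^2/2}.
\]
Let $R=5a$ and $M=2e^{11a^2/2}$, so that $|h|\leq M$ and $|h'|\leq aM$ on $[-R,R]$. Expand $h$ on this interval in a cosine series,
\[
h(u)=\sum_{j\geq0}c_j\cos\frac{\pi j(u+R)}{2R}.
\]
We have $|c_0|\leq M$, and Parseval's identity for $h'$ gives $\sum_jj^2c_j^2\leq(RaM)^2$. Since $\beta\leq1/20$, the Cauchy--Schwarz inequality yields $\sum_j|c_j|\leq K^{0.3}$ and $\sum_{j>K}|c_j|\leq1/2$ for large $K$. Let $\tilde h$ be the partial sum over $j\leq K$, with coefficients computed to within a total error of $1/2$. Then $|\tilde h-h|\leq1$ on $[-R,R]$. The full series is a reflected periodic extension of $h$, so $|\tilde h|\leq M+1$ on $\R$. Finally,
\[
\E_\gamma\big[e^{2a|u|+a^2}\one\{|u|>R\}\big]=2e^{3a^2}\gamma\{u>3a\}\leq2e^{-3a^2/2},
\]
and so $\|\tilde h-h\|\leq2$ for large $K$.

Put $g=\Pi\tilde h(u)$. This function is symmetric, and $\|D-D^\circ\|\leq2$, so $D$ satisfies both bounds.

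\medskip\noindent{\bf Admissibility.}
For real $\omega$ and $\phi$,
\[
\Pi\cos(\omega\sqrt t\,u+\phi)=\operatorname{Re}\Big[e^{\mathrm i\phi}\prod_{i=1}^t\big(e^{\mathrm i\omega x_i}-e^{-\omega^2/2}\big)\Big].
\]
The real and imaginary parts of each factor are centered and bounded by $2$. Expanding gives $2^t$ products of centered functions bounded by $1$, with coefficients at most $2^t$ in absolute value. Hence $g$ is a sum of $2^t(K+1)$ such products, with total weight at most $4^t(K^{0.3}+1)\leq K^{1/2}$. \qed

\subsection{Proof of Lemma~\ref{lem:rot}}
Fix an orthonormal basis of the hyperplane orthogonal to $\theta_S$ in $\R^S$. Write $D=D(u,y)$, where $y\in\R^{t-1}$ collects the coordinates in this basis. Given $\mu_K$, the matrix $O$ maps the basis to a uniformly random orthonormal frame $V\in\R^{p\times(t-1)}$ in $\theta_K^\perp$. Given $V$ as well, the $Y_i$ are independent with density
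\[
f(u)+\eps D(u,V^Tx),\qquad u=\ip x{\theta_K},
\]
where $f(u)=1+\eps(e^{au-a^2/2}-1)\geq1/2$ is the density of $P_{\mu_K}$. Let $\chi^2$ be the chi-square divergence of the law of $(Y_1,\dots,Y_n)$, averaged over $V$, from $P_{\mu_K}^{\otimes n}$. Let $V'$ be an independent copy of $V$. Since $\E_\gamma D=0$,
\begin{equation}\label{eq:second}
1+\chi^2=\E_{V,V'}\Big(1+\eps^2\,\E_\gamma\frac{D(u,V^Tx)\,D(u,V'^Tx)}{f(u)}\Big)^n .
\end{equation}

For fixed $u$, expand $D(u,\cdot)$ in Hermite polynomials of $y$. The constant term is $D_0(u)=\E[D\mid u]$. The linear term vanishes. Indeed, $D$ is symmetric, so the coefficient vector of that term is fixed by all permutations of $S$, and it is also orthogonal to $\theta_S$.

The pair $(V^Tx,V'^Tx)$ is independent of $u$ and has cross-covariance $W=V^TV'$. We apply Lemma~\ref{lem:corr} to $D(u,\cdot)-D_0(u)$ for each $u$, and obtain
\[
\E_\gamma\frac{D(u,V^Tx)\,D(u,V'^Tx)}{f(u)}\leq2\|D_0\|^2+2\|W\|_{\mathrm{op}}^2\|D\|^2 .
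\]
With $\Gamma=2n\eps^2\|D\|^2$, equation \eqref{eq:second} now gives
\[
1+\chi^2\leq\exp\big(2n\eps^2\|D_0\|^2\big)\ \E\exp\Big(\Gamma\sum_{i,j}W_{ij}^2\Big).
\]

The first exponent is at most $K^{-\delta+o(1)}$, by \eqref{eq:nsmall} and Lemma~\ref{lem:g}. Each $W_{ij}$ is distributed as a coordinate of a uniform unit vector in $\R^{p-1}$, so its even moments are at most those of $N(0,1/(p-1))$. By Jensen's inequality the second factor is at most
\[
\E\exp(\Gamma t^2W_{11}^2)\leq\Big(1-\frac{2\Gamma t^2}{p-1}\Big)^{-1/2},
\]
provided that $2\Gamma t^2<p-1$. Finally, \eqref{eq:nrange} and Lemma~\ref{lem:g} give
\[
\Gamma t^2/p\leq C\,t^3K^{-\beta/(2t)}\to0,
\]
because $t\log t=o(\log K)$. Hence $\chi^2\to0$, and so does the total variation distance. \qed

\subsection{Proof of Lemma~\ref{lem:lwe}}
Consider four laws for $N$ arrays $y\in(\R/\Z)^{t\times d}$.
\begin{enumerate}[(L1)]
\item All entries are independent and uniform.
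\item Draw uniform vectors $c_j\in\Z_q^\ell$, $j\in[t]\times[d]$, once. Each array is $y_j=\ip{c_j}w/q+e_j$, with a fresh uniform $w$ and fresh independent $e_j\sim N(0,t/\ell)$.
\item As in (L2), but first draw $S$ and condition the vectors on $\sum_{j\in S}c_j=0$.
\item Draw $S$. Each array is uniform subject to $\sum_{j\in S}y_j=e\bmod1$, with a fresh $e\sim N(0,t^2/\ell)$.
\end{enumerate}
Given $y$, draw independent signs $z_j$ with means $\cos(2\pi y_j)$. Under (L1) they are uniform. Under (L4), every nonconstant monomial in $z$ has mean zero except $\prod_{j\in S}z_j$, which has mean $2^{1-t}\E\cos(2\pi e)=\lambda$. So the test distinguishes (L1) from (L4) with advantage $1/2$.

The laws (L2) and (L3) are statistically close. Let $Z$ count the sets $S$ with $\sum_{j\in S}c_j=0$. The likelihood ratio of the vectors $c_j$ is $Z/\E Z$. The $d^t$ events counted by $Z$ are pairwise independent and have probability $q^{-\ell}$. So the total variation distance is at most $(q^\ell/d^t)^{1/2}\leq q^{-\ell/2}$.

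The test therefore has advantage at least $1/5$ between (L1) and (L2), or between (L3) and (L4). We show that in both cases it distinguishes uniform values from $N$ batches of LWE samples that share the vectors $c_j$ and have independent secrets. A hybrid argument over the $N$ secrets then proves the lemma.

In the first case, add independent noise to raise the variance from $1/\ell$ to $t/\ell$.

In the second case, choose $S$ and $j_0\in S$. Fill all entries except $j_0$ with the given values, and put $y_{j_0}=-\sum_{j\in S\setminus\{j_0\}}y_j$. If the values are LWE samples, the noise in this array is Gaussian with a known covariance $\Sigma$, which satisfies $\Sigma\preceq(t/\ell)I$ and $\Sigma\one_S=0$. Add independent $N(0,(t/\ell)I-\Sigma)$ noise to each array. LWE samples then produce (L3). Uniform values produce (L4), because the added noise has a sum over $S$ of variance $t^2/\ell$. \qed

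\section{Supporting lemmas}

\begin{lem}[Shifted Hermite polynomials]\label{lem:hermite}
If $Z\sim N(b,1)$, then
\[
\E H_m(Z)=b^m/\sqrt{m!},\qquad\E H_m(Z)^2\leq e^{2|b|\sqrt m},\qquad\E H_m(Z)^4\leq9^me^{4|b|\sqrt m}.
\]
\end{lem}
\begin{proof}
We have $H_m(b+x)=\sum_j\binom mj^{1/2}b^jH_{m-j}(x)/\sqrt{j!}$. This gives the mean, and shows that the second moment is $\sum_j\binom mjb^{2j}/j!\leq\sum_j(mb^2)^j/(j!)^2\leq e^{2|b|\sqrt m}$. The last bound follows from hypercontractivity: $\E P^4\leq9^m(\E P^2)^2$ for every polynomial $P$ of degree at most $m$ in Gaussian variables \cite[Chapter 5]{Janson}.
\end{proof}

\begin{lem}[Correlated Gaussian vectors]\label{lem:corr}
Let $y,y'$ be jointly Gaussian standard vectors with cross-covariance $W$. If $\phi\in L^2(\gamma)$ has no Hermite components of degree $0$ or $1$, then $|\E\phi(y)\phi(y')|\leq\|W\|_{\mathrm{op}}^2\|\phi\|^2$.
\end{lem}
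\begin{proof}
Identify the degree $j$ component of $\phi$ isometrically with a symmetric tensor $\phi_j$. Wick's formula \cite[Chapter 3]{Janson} gives $\E\phi(y)\phi(y')=\sum_{j\geq2}\ip{\phi_j}{W^{\otimes j}\phi_j}$, and $\|W\|_{\mathrm{op}}\leq1$.
\end{proof}

\begin{lem}[The mixture dominates half a Gaussian]\label{lem:cover}
There is $c>0$ such that $\E\,\gamma\{f_-<1/2\}\leq\exp(-K^c)$ for large $K$.
\end{lem}
\begin{proof}
Let $\sigma^2=\rho/p$, and fix $x$ with $||x|^2-p|\leq p^{2/3}$. The remaining $x$ have Gaussian measure at most $2\exp(-p^{1/3}/8)$. For $j=1,2$,
\[
\E L_{\mu_1}(x)^j=(1+j\sigma^2)^{-p/2}\exp\Big(\frac{j^2\sigma^2|x|^2}{2(1+j\sigma^2)}\Big)=(1+o(1))\,e^{j(j-1)\rho/2}.
\]
Independent nonnegative variables $Z_k$ satisfy $\Prob(\sum_k(Z_k-\E Z_k)\leq-b)\leq\exp(-b^2/(2\sum_k\E Z_k^2))$, as one sees from $e^{-z}\leq1-z+z^2/2$ for $z\geq0$. Taking $b=K/3$ gives $\Prob(f_-(x)<1/2)\leq\exp(-K^{1-\beta}/20)$. Now integrate over $x$.
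\end{proof}

\begin{lem}[Finding heavy components]\label{lem:heavy}
Given query access to $F:\R^N\to[0,1]$, one can output at most $2/\tau$ subsets of $[N]$, each of size at most $k$, in time polynomial in $N$, $2^k$ and $1/\tau$. With probability at least $9/10$, they include every $T$ with $|T|\leq k$ and $\|F_T\|^2\geq\tau$.
\end{lem}
\begin{proof}
For $U\subset[j]$, let $w_j(U)=\sum_{T:\,T\cap[j]=U}\|F_T\|^2$. Let $x\sim\gamma$, and let $x^U$ be obtained from $x$ by resampling the coordinates in $[j]\setminus U$. Then $\E F(x)F(x^U)=\sum_{U'\subset U}w_j(U')$. By M\"obius inversion, $w_j(U)$ is a signed sum of $2^{|U|}$ such expectations. For $|U|\leq k$ it can therefore be estimated within $\tau/4$ by sampling, with error probability at most $\tau/(40N)$.

Start from the empty set. At stage $j=1,\dots,N$, consider each retained set with and without the element $j$. Retain those of size at most $k$ whose estimate is at least $3\tau/4$, and give up if there are more than $2/\tau$. If all estimates are accurate, the retained sets have $w_j(U)\geq\tau/2$. There are then at most $2/\tau$ of them, since $\sum_Uw_j(U)\leq1$. Also, $T\cap[j]$ is retained at every stage for each required $T$. At most $4N/\tau$ estimates are made.
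\end{proof}

\end{document}
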